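\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cY}{{\mathcal Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title{Stark-Wannier resonances in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Wannier ladders of an isolated group of Bloch bands give rise to quantum resonances in crystals of any dimension, with widths exponentially small in the electric field. Earlier existence theorems were one-dimensional. The periodic potential is analytic, and the field is weak and parallel to a reciprocal lattice vector outside an explicit set of channeling directions. For trigonometric polynomials only finitely many hyperplanes are excluded. In dimension two only finitely many directions are excluded, for any analytic potential. Some exclusion is necessary: in a channeling direction the resolvent can have a natural boundary and no poles.

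\bigskip

{\it AMS classification (MSC 2020):} 81Q15, 81U24, 35B34.
\end{abstract}

\maketitle

\section{Introduction}

In units with $\hbar=2m=1$, an electron in a crystal and a homogeneous electric field is described by the Stark-Wannier operator
\[
H_F=-\Delta+V(x)-F\,e\cdot x \qquad\mbox{on } L^2(\R^d).
\]
Here $V$ is periodic with respect to a lattice $\Gamma$, $F>0$ and $|e|=1$. Wannier \cite{W} considered fields parallel to a primitive vector $b$ of the dual lattice $\Gamma^*$, that is, $e=b/|b|$. Then $H_F$ commutes with the translations of $\Gamma_\perp=\Gamma\cap e^\perp$. It is therefore a direct integral of operators $H=H_F(k)$ on the cylinder $\R^d/\Gamma_\perp$, acting on functions with $u(x+\gamma)=e^{ik\cdot\gamma}u(x)$ for $\gamma\in\Gamma_\perp$. If the coupling between the Bloch bands is dropped, each band produces a ladder of eigenvalues with step $Fa$, where $a=2\pi/|b|$. The meaning of these ladders for the true operator was long disputed (see \cite{N1}). They are expected to become resonances.

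The notion of resonance which we use is that of Herbst and Howland \cite{HH}. For analytic $V$ and small $\theta>0$ let
\[
H^\theta=-\Delta+V(x+i\theta e)-F\,e\cdot x-iF\theta
\]
on the cylinder. Suppose that the spectrum of $H^\theta$ in a half-plane $\Im z>-\eta$, $\eta>0$, is discrete. Then the cut-off resolvents
\[
\cR_r(z)=\chi_r(H-z)^{-1}\chi_r,\qquad \chi_r=\one_{[-r,r]}(-ie\cdot\nabla),
\]
continue meromorphically from $\Im z>0$ to that half-plane, and their poles are the eigenvalues of $H^\theta$. The poles with $\Im z<0$ are the \emph{resonances}.

In dimension one their existence has been established in several regimes. Agler and Froese \cite{AF} treated strong fields. Combes and Hislop \cite{CH} and Bentosela and Grecchi \cite{BeG} treated the semiclassical limit. For weak fields and a fixed potential with finitely many gaps, existence and exponentially small widths are known \cite{Av,BD,GMS,GS,BuG}. Sacchetti \cite{S} proved existence for every non-constant analytic potential, with the bound $O(F^2)$ on the widths, and he expected exponential smallness \cite[Remark 2]{S}. See \cite{FK} for resonances far from the real axis.

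In higher dimension, adiabatic theory provides long-lived states \cite{N1,N2}, and complex ladders have been computed numerically for planar lattices \cite{GKKK}. We know of no theorem which continues the resolvent or produces a pole when $d\ge2$, apart from what separation of variables gives.

The obstacle is geometric. For $d=1$ a fast electron hardly feels the lattice, and so the essential spectrum of $H^\theta$ is the line $\Im z=-F\theta$. For $d\ge2$ the Bragg planes are unbounded. An arbitrarily fast electron moving almost parallel to a family of lattice planes is reflected back and forth between them, a phenomenon known as \emph{channeling}. The lattice force on such an electron is of order one and dominates the external force $F$.

Here we prove that the resonances exist in every dimension and have exponentially small widths. The main new step is to treat the Bragg planes in momentum space like the collision planes of a many-body problem. Graf's convex function \cite{G}, in the form of \cite{DG}, then yields an observable which increases along all fast trajectories, channeled or not. This works as long as the field has a component along every channel. We also show that the conclusion can fail when it does not.

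The other tools are adapted from earlier work. The momentum was used as a conjugate operator for $d=1$ in \cite{BCDSSW}, and the passage from a Mourre estimate to spectral deformation is studied in \cite{EMR}. The adiabatic iteration is that of Joye and Pfister \cite{JP} (see also \cite{N2}). The principle that quasimodes force resonances is taken from Tang and Zworski \cite{TZ} and Stefanov \cite{St}. We also use the exponential weights of Froese and Herbst \cite{FH} and a Fourier argument of Burq and Zworski \cite{BZ}. The versions we need are proved below.

The sections are arranged in this way.

\S2 contains the statements, and \S3 the momentum representation.

In \S4 we study the Bragg planes and prove a positive commutator estimate.

In \S5 we derive from it the spectral properties of $H^\theta$.

In \S6 we decouple the bands and prove Theorem \ref{T1}.

In \S7 we turn to the channeling directions and prove Theorems \ref{T2} and \ref{T3}.

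\subsection*{Notation}
\begin{itemize}
\item[-] For $v\in\R^d$ we write $v_1=e\cdot v$ and $v_\perp=v-v_1e$. The momentum is $p$, and $\partial_1=\partial/\partial p_1$. The orthogonal projection onto a subspace $Y$ is $\pi_Y$.
\item[-] We always assume $0<F\le1$, and we set $Q=(2+|b|)/F$.
\item[-] Unless otherwise stated, the positive constants $c,C$ and those in $O(\cdot)$ depend only on $\Gamma$, $V$ and the numbers $R,N$ below. In particular they do not depend on $F$, $b$ or $k$.
\item[-] Scalar products are antilinear in the first argument, and $\|\cdot\|_2$ is the Hilbert-Schmidt norm.
\end{itemize}

\section{Main results}

Let $V$ be real, analytic and of mean zero:
\[
V(x)=\sum_{g\in\Gamma^*}V_ge^{ig\cdot x},\qquad V_0=0,\qquad \sum_g|V_g|e^{R|g|}<\infty
\]
for some $R>0$. We call $g$ a \emph{frequency} of $V$ if $V_g\neq0$. Let $E_1(k)\le E_2(k)\le\dots$ be the band functions of $-\Delta+V$. We assume that for some $N\ge1$
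\begin{equation}\label{gap}
E_N(k)<E_{N+1}(k)\qquad\mbox{for all }k\in\R^d .
\end{equation}
This holds whenever $-\Delta+V$ has a spectral gap. Let $P_0$ be the projection onto the first $N$ bands. The spectrum of the decoupled band approximation $P_0HP_0$ on $\Ran P_0$ consists of the \emph{Wannier levels} $\cE_n$, $n\in\Z$. Listed in increasing order with multiplicity, they satisfy $\cE_{n+N}=\cE_n+Fa$ (see \S\ref{SecBloch}).

\begin{theorem}\label{T1}
Let $d\ge1$. There are constants $C_0,C,c,F_0>0$ with the following property. Suppose that
\begin{equation}\label{NC}
\begin{gathered}
\mbox{$b$ lies in no proper subspace of $\R^d$ spanned by}\\
\mbox{frequencies of $V$ of length at most $C_0\log Q$.}
\end{gathered}
\end{equation}
Then the following holds for every $k$.
\begin{itemize}
\item[(i)] There are $\theta\in(0,R)$ and $\eta\ge Q^{-C}$ such that the spectrum of $H^\theta$ in the half-plane $\Im z>-\eta$ is discrete and contained in $\Im z<0$.
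\item[(ii)] If $F<F_0$ and $|b|\le e^{c/F}$, this half-plane contains $N$ ladders of resonances. Precisely, it contains resonances $z_n$, $n\in\Z$, none listed more often than its multiplicity, such that
\[
z_{n+N}=z_n+Fa,\qquad |z_n-\cE_n|\le CF^2,\qquad 0<-\Im z_n\le e^{-c/F}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
For $d=1$ condition (\ref{NC}) is void, and (\ref{gap}) holds for some $N$ if $V$ is not constant. The theorem then gives the exponential bound expected in \cite{S}.
\end{remark}

\begin{remark}
If $V$ is a trigonometric polynomial, as for optical lattices, the theorem applies as $F\to0$ to every fixed $b$ outside finitely many hyperplanes.
\end{remark}

\begin{remark}
For any analytic $V$ and $d\ge2$, the theorem covers almost all rational directions at a given weak field. Indeed, among the $b$ with $|b|\le\beta$, $\beta$ large, those violating (\ref{NC}) lie in at most $C\log^{d(d-1)}(\beta/F)$ hyperplanes. Their proportion is thus at most $C\beta^{-1}\log^{d(d-1)}(\beta/F)$. For $\beta=F^{-1/2}$ this tends to zero with $F$, while the step $Fa$ remains much larger than the error $F^2$.
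\end{remark}

If $V$ has infinitely many frequencies, a fixed $b$ may violate (\ref{NC}) once $F$ is very small. In the plane we can remove this restriction.

\begin{theorem}\label{T2}
Let $d=2$. There are $b_0,C,c,F_0>0$ such that, if $F<F_0$ and $b_0\le|b|\le e^{c/F}$, then {\rm(i)} and {\rm(ii)} hold for every $k$, with some $\eta>0$ in place of $\eta\ge Q^{-C}$, whether or not {\rm(\ref{NC})} holds. In particular, in all but finitely many rational directions the resonances exist for all small $F$.
\end{theorem}

We do not know whether Theorem \ref{T2} has an analogue for $d\ge3$ and general analytic $V$. The last theorem shows that exceptional directions do occur.

\begin{theorem}\label{T3}
Let $d\ge2$, and suppose that a multiple of $b$ is a frequency of $V$. For small $F$ there is a number $\gamma(F)\in(0,e^{-c_b/F}]$, where $c_b>0$, with the following property. For each $k$, almost every small $F$ and all large $r$, the operator-valued function $\cR_r$ has no meromorphic continuation to a connected open set which contains the upper half-plane and meets the line $\Im z=-\gamma(F)$.

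If $V$ is the sum of the cosines of the $d$ coordinates and $b$ is a coordinate vector, then $\cR_r$ is analytic above this line. For those $F$ its continuation therefore has no poles at all, although {\rm(\ref{gap})} holds with $N=1$.
\end{theorem}

\section{Preliminary results}

\subsection{Momentum representation}
The Fourier transform maps the functions on the cylinder to $L^2(\cP)$, where
\[
\cP=k+\Gamma^*+\R e
\]
is a discrete union of parallel lines with the length measure. It gives
\[
H=H_0+V,\qquad H_0=|p|^2-iF\partial_1,\qquad V=\sum_gV_gT_g,
\]
with $(T_g\psi)(p)=\psi(p-g)$. Conjugation by $\exp(i(p_1^3/3+|p_\perp|^2p_1)/F)$ turns $H_0$ into $-iF\partial_1$. Hence $H_0$ and $H$ are self-adjoint on the maximal domain $\cD$ of $H_0$, and $C_c^\infty(\cP)$ is a core.

Each point of $\cP$ is uniquely of the form $k+g+se$ with $g\in\Gamma^*$ and $0\le s<|b|$. So $\cP\cap\{|p|\le M\}$ has length at most $C|b|M^d$ for $M\ge1$. The explicit kernel of $(-iF\partial_1-w)^{-1}$ now gives
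\begin{equation}\label{HS}
\|\one_{|p|\le M}(H_0-w)^{-1}\|_2^2\le \frac{CQM^d}{\Im w},\qquad \Im w>0 .
\end{equation}

The \emph{Bragg plane} of $g$ is the zero set of
\[
\omega_g(p)=|p+g|^2-|p|^2=2g\cdot p+|g|^2 .
\]
Let $m(p)$ be smooth in $p_1$, with $m$, $\partial_1m$ and $\omega_gm$ bounded. Then $T_gm$ preserves $\cD$ and
\begin{equation}\label{comm}
[H_0,T_gm]=T_g(\omega_gm-iF\partial_1m).
\end{equation}

\subsection{Analytic distortion}
For $|\Re\theta|<R$ we have
\[
H^\theta=H_0-iF\theta+\sum_gV_ge^{-\theta g_1}T_g ,
\]
and this equals $e^{-\theta p_1}He^{\theta p_1}$ for imaginary $\theta$. By analyticity in $\theta$,
\begin{equation}\label{AC}
\cR_r(z)=\chi_re^{\theta p_1}(H^\theta-z)^{-1}e^{-\theta p_1}\chi_r
\end{equation}
for large $\Im z$. If the spectrum of $H^\theta$ is discrete in $\Im z>-\eta$, this formula continues $\cR_r$. The algebraic multiplicity of an eigenvalue is the rank of the residue of $\cR_r$ for large $r$. Thus the eigenvalues and their multiplicities do not depend on $\theta$, and none has $\Im z>0$. A real one is an eigenvalue of $H$, by the spectral theorem.

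For $\gamma\in\Gamma$ the function $e^{i\gamma\cdot p}$ commutes with all $T_g$, so
\begin{equation}\label{ladder}
e^{-i\gamma\cdot p}H^\theta e^{i\gamma\cdot p}=H^\theta+F\gamma_1 .
\end{equation}
Since $\gamma_1$ runs through $a\Z$, resonances come in ladders of step $Fa$.

\subsection{Bloch decomposition}\label{SecBloch}
Identify $\psi\in L^2(\cP)$ with the $\ell^2(\Gamma^*)$-valued function $\psi(s)_g=\psi(k+g+se)$, which satisfies $\psi(s+|b|)=T_{-b}\psi(s)$. Then
\[
H=-iF\frac{d}{ds}+h(s),\qquad h(s)=(k+g+se)^2+V ,
\]
and $h(s)$ is the Bloch operator with eigenvalues $E_n(k+se)$. The projection $P_0$ acts as the spectral projection $P_0(s)$ onto the first $N$ of them.

More generally, let $P(s)$ be a smooth family of orthogonal projections of rank $N$, with $P(s+|b|)=T_{-b}P(s)T_b$ and $|p|^2P(s)$ bounded. Then $[H,P]$ is bounded, $P$ preserves $\cD$, and $PHP$ is self-adjoint on $\Ran P$. Complex vector bundles over a circle are trivial. In an orthonormal frame, $PHP$ is therefore $-iF\,d/ds$ plus a Hermitian $N\times N$ matrix function on $\R/|b|\Z$. A number $\lambda$ is an eigenvalue exactly when $e^{-i\lambda|b|/F}$ is an eigenvalue of the unitary monodromy matrix. So the spectrum consists of $N$ ladders of step $Fa$, counted with multiplicity. For $N=1$ and $P=P_0$, with frame $u(s)$, one finds Wannier's formula
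\[
\cE_n=\frac1{|b|}\int_0^{|b|}\big[E_1(k+se)-iF\langle u(s),u'(s)\rangle\big]\,ds+nFa .
\]

\section{Geometry of the Bragg planes and the escape estimate}

The commutator $i[H,p_1]=F-e\cdot\nabla V$ has no sign. We correct $p_1$ by a bounded operator.

\begin{definition}
Let $M\ge Q$. We say that $H$ satisfies an \emph{escape estimate of size $M$} if there is a bounded self-adjoint $B$, preserving $\cD$, with $\|B\|\le M$, $\|[H,B]\|\le M$ and
\begin{equation}\label{esc}
\cC_B:=F-e\cdot\nabla V+i[H,B]\ \ge\ M^{-1}-\one_{|p|\le M}.
\end{equation}
\end{definition}

Fix $\kappa\ge L\ge2$. Let $\cG$ be the set of frequencies of length at most $L$. Let $\cY$ consist of $\{0\}$, $\R^d$ and all subspaces spanned by elements of $\cG$. There is $c_0\in(0,1]$ such that all non-zero exterior products of vectors of $\Gamma^*$ have norm at least $c_0$. Hence
\begin{equation}\label{angle}
\dist(g,Y)\ge c_0L^{1-d}\qquad\mbox{for }Y\in\cY,\ g\in\Gamma^*\setminus Y .
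\end{equation}
In particular, if $e\notin Y$ then
\[
\dist(e,Y)\ge\delta:=c_0L^{1-d}/(1+|b|).
\]
Put $\rho_0=0$, $\rho_j=\kappa(20L^d/c_0)^j$ for $j\ge1$, and
\[
K=\rho_d,\qquad \cT=\bigcup_{Y\in\cY,\ e\in Y}\{p:\ |\pi_Yp|\le2K\}.
\]

\begin{lemma}\label{LGraf}
There is a real $\alpha\in C^\infty(\R^d)$ such that
\begin{itemize}
\item[(a)] $|\alpha(p)-p_1|\le K$ and $|\nabla\alpha|\le CL^{d^2}$;
\item[(b)] $\partial_1\alpha\ge\delta^2(1-\one_\cT)$;
\item[(c)] $\alpha(p+g)=\alpha(p)$ if $g\in\cG$ and $|g\cdot p|\le2\kappa L$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the convex function
\[
f(p)=\frac12\max_{Y\in\cY}\big(|p-\pi_Yp|^2+\rho_{\dim Y}^2\big).
\]
Outside a closed null set the maximizer $Y=Y(p)$ is unique and locally constant. Let $j=\dim Y$. Comparison with $\{0\}$ gives $|\pi_Yp|\le\rho_j$. If $g\in\cG\setminus Y$, comparison with $Y+\R g$ shows that the component of $p$ along $g-\pi_Yg$ has length at least $(\rho_{j+1}^2-\rho_j^2)^{1/2}\ge\rho_{j+1}/2$. By (\ref{angle}),
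\begin{equation}\label{nonres}
|g\cdot p|\ge\tfrac12c_0L^{1-d}\rho_{j+1}-L\rho_j\ge9\kappa L\qquad\mbox{for }g\in\cG\setminus Y(p).
\end{equation}

Let $\phi\ge0$ be a fixed even mollifier supported in the unit ball, let $\phi_\kappa=\kappa^{-d}\phi(\cdot/\kappa)$, and set $\alpha=\phi_\kappa*\partial_1f$. Almost everywhere $|\partial_1f-p_1|=|e\cdot\pi_{Y(p)}p|\le K$. So $|\alpha-p_1|\le K$ and $|\nabla\alpha|\le1+CK/\kappa$, which is (a).

By convexity, $\partial_1^2f$ is a measure which dominates $\dist(e,Y(q))^2dq$. Thus $\partial_1\alpha\ge0$. If $\partial_1\alpha(p)<\delta^2$, then $e\in Y(q)$ for some $q$ with $|q-p|\le\kappa$. In that case $|\pi_{Y(q)}p|\le K+\kappa$, so $p\in\cT$. This is (b).

Finally let $g\in\cG$ and $|g\cdot p|\le2\kappa L$. For $|q-p|<3\kappa$ we have $|g\cdot q|<5\kappa L$. By (\ref{nonres}), $g\in Y(q)$ and hence $g\cdot\nabla f(q)=0$ for almost all such $q$. Therefore $g\cdot\nabla\alpha=0$ in the ball $|q-p|<2\kappa$. Since $|g|\le\kappa$, we get (c).
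\end{proof}

\begin{theorem}\label{TEsc}
Take $L=C_0\log Q$ and $\kappa=e^L$, with $C_0$ a large constant. Then there is a bounded self-adjoint $B$, preserving $\cD$, such that
\begin{equation}\label{preesc}
\cC_B\ge F\delta^2\big(\tfrac12-\one_\cT\big).
\end{equation}
The numbers $\|B\|$, $\|[H,B]\|$, $K$ and $(F\delta^2)^{-1}$ are at most $Q^C$. In particular, if {\rm(\ref{NC})} holds, $H$ satisfies an escape estimate of size $Q^C$.
\end{theorem}

\begin{proof}
Let $m_g(p)=\alpha(p+g)-\alpha(p)$, so that $[V,\alpha]=-\sum_gV_gT_gm_g$. By (a), $|m_g|\le CL^{d^2}|g|$ and $|\partial_1m_g|\le CL^{d^2}$. By (c), $|\omega_g|\ge3\kappa L$ on the support of $m_g$ when $g\in\cG$. For these $g$, the function $m_g/\omega_g$ and its derivative $\partial_1(m_g/\omega_g)$ are thus $O(L^{d^2}/\kappa)$. Set
\[
X=\sum_{g\in\cG}V_gT_g\frac{m_g}{\omega_g},\qquad B=\alpha-p_1+X .
\]
The quotient $m_g/\omega_g$ is symmetric under the exchange of $p$ and $p+g$, so $X$ is self-adjoint. By (\ref{comm}), the main part of $[H_0,X]$ cancels the terms of $[V,\alpha]$ with $g\in\cG$. Also $\sum_{|g|>L}|g||V_g|\le Ce^{-RL/2}$. Hence
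\[
\cC_B=i[H,\alpha+X]=F\partial_1\alpha+O\big(L^{d^2}(e^{-L}+e^{-RL/2})\big).
\]
Now $F\delta^2\ge c_0^2L^{2-2d}Q^{-2}$ and $Q=e^{L/C_0}$. For $C_0$ large, the error is at most $F\delta^2/2$ for all $Q\ge2$, and (b) gives (\ref{preesc}). The polynomial bounds follow from (a) and the last formula.

Under (\ref{NC}) the only $Y\in\cY$ containing $e$ is $\R^d$, so $\cT=\{|p|\le2K\}$. Since $F\delta^2\le1$, (\ref{esc}) follows.
\end{proof}

\section{Spectral analysis of the distorted operator}

Throughout this section $H$ satisfies an escape estimate of size $M$, and $\chi=\one_{|p|\le M}$.

\subsection{Continuation of the resolvent}

We use the regularized determinant of a Hilbert-Schmidt operator $A$. It is continuous and analytic in $A$, it vanishes exactly when $1+A$ is not invertible, and it satisfies Carleman's inequalities \cite[\S XI.6]{DS}:
\[
|{\det}_2(1+A)|\le e^{\|A\|_2^2/2},\qquad
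\|{\det}_2(1+A)\,(1+A)^{-1}\|\le e^{(1+\|A\|_2^2)/2}.
\]

\begin{lemma}\label{LCont}
Let $\theta=c_1M^{-3}$, with $c_1$ a small constant, and $\eta=\theta/(4M)$. The spectrum of $H^\theta$ in $\Im z>-2\eta$ is discrete. There are an analytic function $D$ on this half-plane and a number $J$, with $\eta^{-1}\le J\le M^C$, such that
\[
|D(z)|\le e^J,\qquad\|D(z)(H^\theta-z)^{-1}\|\le e^J\qquad\mbox{for }\Im z\ge-\eta,
\]
and $|D(z)|\ge1/2$ for $\Im z\ge J$.
\end{lemma}

\begin{proof}
We have $H^\theta=H-i\theta(F-e\cdot\nabla V)+O(\theta^2)$. The operator $S=1-\theta B$ and its inverse have norm at most $2$ and preserve $\cD$. Moreover
\[
SH^\theta S^{-1}=H^\theta+\theta[H^\theta,B]S^{-1}=H-i\theta\,\cC_B+O(\theta^2M^2).
\]
For small $c_1$ the error is at most $\theta/(2M)$. Let $G=SH^\theta S^{-1}-i\theta\chi$. Then $\|G-H_0\|\le C$, and $\Im G\le-2\eta$ by (\ref{esc}). So $\|(G-z)^{-1}\|\le(\Im z+2\eta)^{-1}$ for $\Im z>-2\eta$, and
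\[
S(H^\theta-z)S^{-1}=(1+A(z))(G-z),\qquad A(z)=i\theta\chi(G-z)^{-1}.
\]
Use (\ref{HS}) with $w=z+2i$. It shows that $A(z)$ is Hilbert-Schmidt, and that $\|A(z)\|_2^2\le M^C/(2+\Im z)$ for $\Im z\ge-\eta$. The analytic Fredholm theorem gives the discreteness of the spectrum. The function $D={\det}_2(1+A)$ has the required properties if $J$ is a large power of $M$.
\end{proof}

\subsection{Absence of real eigenvalues}

We first show that an eigenfunction cannot decay exponentially in the direction of the field. Let $\Lambda$ be a subgroup of $\Gamma^*$, and let $k\in\R^d$, $E\in\R$ and $\tau>0$. For functions $u=u_g(s)$ on $\Lambda\times\R$ which are $C^1$ in $s$, set
\[
(\cK u)_g=-iFu_g'+\big(|p|^2+2i\tau p_1-\tau^2-E\big)u_g+\sum_{g'\in\Lambda}V_{g'}u_{g-g'},\qquad p=k+g+se .
\]

\begin{lemma}\label{LLiou}
If $u$ is bounded and $\cK u=0$, then $u=0$.
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the supremum norm, and constants may depend on all fixed parameters. Let $\nu=\sum_{g\in\Lambda}|V_g|$. Without the potential, the homogeneous solutions have modulus proportional to $e^{\tau p_1^2/F}$. We integrate from $s=+\infty$ if $p_1\ge0$, and from $s=-\infty$ otherwise. For any bounded $u$ with $\cK u$ bounded this gives
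\begin{equation}\label{apriori}
\begin{aligned}
|u_g(s)|&\le\frac{\|\cK u\|+\nu\|u\|}{F}\int_0^\infty e^{-\tau(2|p_1|t+t^2)/F}dt\\
&\le\frac{\|\cK u\|+\nu\|u\|}{\max(2\tau|p_1|,\sqrt{\tau F})}.
\end{aligned}
\end{equation}
This proves the lemma for $\Lambda=\{0\}$, and for any $\Lambda$ if $\tau>\nu^2/F$. We continue by induction on the rank of $\Lambda$. Changing $E$, we may assume that $k$ lies in the span of $\Lambda$ and $e$.

\emph{Step 1.} Let $I\subset(0,\infty)$ be compact. We claim that there are $C,\rho$ such that, for $\tau\in I$ and all bounded $u$ with $\cK u$ bounded,
\begin{equation}\label{semiF}
\|(1+|p_1|)u\|\le C\Big(\|\cK u\|+\sup_{|p|\le\rho}|u|\Big).
\end{equation}
By (\ref{apriori}) it suffices to bound $\|u\|$. If this fails, there are $\tau_n\to\tau\in I$ and $u_n$ with $\|u_n\|=1$, $\|\cK u_n\|\to0$ and $\sup_{|p|\le n}|u_n|\to0$. Choose points $p_n=k+g_n+s_ne$ where $|u_n|\ge1/2$. Then $|p_n|\to\infty$, and $e\cdot p_n$ is bounded by (\ref{apriori}).

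Along a subsequence, $e\cdot p_n$ converges and each $g\cdot p_n$, $g\in\Lambda$, has a limit in $[-\infty,\infty]$. The $g$ with a finite limit form a subgroup $\Lambda'$. Its rank is smaller than that of $\Lambda$, because $|p_n|\to\infty$. The projection of $p_n$ onto the span of $\Lambda'$ and $e$ converges to a vector $k'$. Define
\[
v_{n,g}(s)=u_{n,g_n+g}(s_n+s)\exp\Big(\frac{is}{F}\big(|p_n+g|^2-|k'+g|^2\big)\Big).
\]
For each $g$, with $p'=k'+g+se$, we have locally uniformly in $s$
\[
-iFv_{n,g}'+\big(|p'|^2+2i\tau p'_1-\tau^2-E\big)v_{n,g}
+\sum_{g'\in\Lambda}V_{g'}e^{2is\,g'\cdot(p_n-k')/F}v_{n,g-g'}\to0 .
\]
By the Arzel\`a-Ascoli theorem we may assume that each $v_{n,g}$ converges locally uniformly to some $v_g$. We pass to the limit in the integrated equation. The exponential tends to $1$ if $g'\in\Lambda'$. The other terms disappear by the Riemann-Lebesgue lemma and dominated convergence. So $(v_g)_{g\in\Lambda'}$ is a bounded solution for the group $\Lambda'$, with $|v_0(0)|\ge1/2$. This contradicts the induction hypothesis.

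\emph{Step 2.} Let $u$ be bounded with $\cK u=0$ and $\tau\in I$. Put $\mu_n=\|(1+|p_1|)u^{(n)}\|$, and $\mu_n=0$ for $n<0$. Differentiation in $s$ gives
\[
\cK u^{(n)}=-2n(p_1+i\tau)u^{(n-1)}-n(n-1)u^{(n-2)} .
\]
The equation for $u^{(n-1)}$ shows that $|u^{(n)}|\le C(\mu_{n-1}+n\mu_{n-2}+n^2\mu_{n-3})$ where $|p|\le\rho+1$. Applying (\ref{semiF}) to difference quotients of $u^{(n-1)}$, we see inductively that $\mu_n$ is finite and that the differentiation is legitimate. Applying it to $u^{(n)}$, we get
\[
\mu_n\le C(n\mu_{n-1}+n^2\mu_{n-2}+n^2\mu_{n-3}),\qquad n\ge1 .
\]
Hence $\mu_n\le C_I^n\,n!\,\mu_0$, and $u$ extends to a bounded analytic function in the strip $|\Im s|\le1/(2C_I)$. For $0<t\le1/(2C_I)$, the function $u(\cdot+it)$ is a bounded solution with $\tau+t$ in place of $\tau$. Take $I=[\tau,\tau+\nu^2/F]$. After finitely many such steps the parameter exceeds $\nu^2/F$, and there the solution vanishes. By analyticity $u=0$.
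\end{proof}

\begin{lemma}\label{LReal}
The operator $H$ has no eigenvalues. Hence all eigenvalues of $H^\theta$ in $\Im z>-\eta$ have $\Im z<0$.
\end{lemma}

\begin{proof}
Let $Hu=Eu$ with $u\ne0$. We work on the cylinder, where $u$ is smooth. Fix $\tau\in(0,1]$. Let $\varphi=\varphi_n(x_1)$ vanish for $x_1\le-1$, with $0\le\varphi'\le\tau$, $\varphi'=\tau$ on $[0,n]$, $\varphi'=0$ for $x_1\ge n+1$, and $|\varphi''|+|\varphi'''|\le C\tau$. Put $v=v_n=e^\varphi u/\|e^\varphi u\|$ and $w=\|\sqrt{\varphi'}\,p_1v\|$. Then $v\in\cD$, and
\[
f:=(H-E)v=-2i\varphi'p_1v+(\varphi'^2-\varphi'')v
\]
is smooth with compact support. It satisfies $\|f\|\le2\sqrt\tau\,w+C\tau$.

We have $\langle v,\cC_Bv\rangle=2\Im\langle v,(p_1+B)f\rangle$. For the term with $p_1$, this follows by differentiating $\langle v,[H,e^{itp_1}]v\rangle$ at $t=0$. Integration by parts gives
\[
\langle v,\cC_Bv\rangle\le-4w^2-\langle v,(\varphi'^2-\varphi'')'v\rangle+2M\|f\|\le-2w^2+CM^2\tau .
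\]
Choose $\tau$ with $CM^2\tau\le1/(2M)$. Then (\ref{esc}) yields
\[
(2M)^{-1}+2w^2\le\|\chi v_n\|^2 .
\]
In particular $Hv_n$ is bounded. If $\|e^{\varphi_n}u\|$ were unbounded, a subsequence of $v_n$ would tend weakly to zero. Since $\chi(H-i)^{-1}$ is compact, $\chi v_n$ would tend to zero along it, which is impossible.

So $e^{\tau x_1}u\in L^2$, and $(1+|x_1|)e^{\tau x_1/2}u$ is integrable on the cylinder. The Fourier transform of $e^{\tau x_1/2}u$ is then a bounded solution as in Lemma \ref{LLiou}, with $\Lambda=\Gamma^*$ and parameter $\tau/2$. Thus $u=0$, a contradiction.
\end{proof}

\subsection{From quasimodes to resonances}

\begin{lemma}\label{LQuasi}
Let $E\in\R$, $\varepsilon>0$ and $1\le m\le N$. Let $\cL\subset\cD$ be an $m$-dimensional space of functions supported in $|p_1|\le r$, such that $\|(H-E)u\|\le\varepsilon\|u\|$ on $\cL$. If $\varepsilon J^5(J+r)\le c$, then the disc $|z-E|\le CJ^3\varepsilon$ contains at least $m$ resonances with $\Im z>-\eta$, counted with multiplicity.
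\end{lemma}

\begin{proof}
Let $f(z)$ be the determinant of the compression of $(H-z)^{-1}$ to $\cL$. It is continued by (\ref{AC}). Near an eigenvalue of $H^\theta$, the compression has the form $A_0(z)+A_1(A_2-z)^{-1}A_3$. Here $A_0$ is analytic and $A_2$ is the restriction of $H^\theta$ to the generalized eigenspace. By the Schur complement formula, $\det(A_2-z)f(z)$ is analytic. So the order of a pole of $f$ is at most the multiplicity of the resonance, and it suffices to find $m$ poles.

Set $y=2\varepsilon$ and $z_0=E+iy$. The identity
\[
(H-z_0)^{-1}u=(E-z_0)^{-1}\big(u-(H-z_0)^{-1}(H-E)u\big)
\]
shows that all singular values of the compression at $z_0$ are at least $1/(2y)$. Thus
\begin{equation}\label{fbounds}
|f(z_0)|\ge(2y)^{-m},\qquad\mbox{while}\qquad |f(z)|\le(\Im z)^{-m}\quad\mbox{for }\Im z>0 .
\end{equation}

By Lemma \ref{LCont} and (\ref{AC}), the function $U=J+2r-\log|D|$ is non-negative and superharmonic in $\Im z\ge-\eta$, and $\log|f|\le mU$ there. Consider the discs with centre $E+iJ$ and radii $J+\eta/2$ and $J+\eta$. By Jensen's formula $D$ has at most $CJ^2/\eta\le CJ^3$ zeros in the smaller disc. So $f$ has at most $CJ^3$ poles in it. The area integral of $U$ over the larger disc is at most $\pi(J+\eta)^2U(E+iJ)\le CJ^2(J+r)$.

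Let $y_1=\beta y$, where $\beta>1$ is a constant to be chosen, and assume $y_1J^5(J+r)\le1$. Then $y_1\le\eta/8$. By the area bound there is $\varrho\in(\eta/4,\eta/2)$ such that the circle $|z-E-iy_1|=\varrho$ contains no pole and the mean of $U$ over it is at most $CJ^4(J+r)$. Let $\Omega$ be the lower half of the disc bounded by this circle. It lies in the smaller of the two discs above.

Reflection in the diameter gives two bounds at the point $z_0\in\Omega$. The harmonic measure of $\Omega$ has density at most $Cy_1/\varrho\le Cy_1J$ on the arc, with respect to the angle. The Green function with pole $\zeta$ is at most $\log(1+2y_1/|z_0-\zeta|)$. By the Poisson-Jensen inequality and (\ref{fbounds}),
\[
m\log\frac1{2y}\le m\log\frac1{y_1}+C+\sum_\zeta\log\Big(1+\frac{2y_1}{|z_0-\zeta|}\Big),
\]
where $\zeta$ runs over the poles in $\Omega$ with multiplicity. The poles with $|z_0-\zeta|\ge y_1J^3$ contribute at most $C$ in total. Each of the others contributes at most $\log(1+2\beta)$, because $\Im\zeta\le0$. If there were fewer than $m$ of the latter, we would have
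\[
m\log(\beta/2)\le C+(m-1)\log(1+2\beta),
\]
with $C$ independent of $\beta$. This is false for a large constant $\beta$.
\end{proof}

\section{Decoupling of the bands and proof of Theorem \ref{T1}}

\subsection{An almost invariant projection}

\begin{lemma}\label{LAd}
There is a constant $c_2>0$ such that, for small $F$, there is a projection $P$ as in \S\ref{SecBloch} with
\[
\|[H,P]\|\le\varepsilon_0:=e^{-c_2/F},\qquad \|p_1P\|\le C .
\]
The eigenvalues $\lambda_n$ of $PHP$ can be numbered so that $\lambda_{n+N}=\lambda_n+Fa$ and $|\lambda_n-\cE_n|\le CF^2$.
\end{lemma}

\begin{proof}
The gap in (\ref{gap}) is uniform in $k$, by continuity and periodicity. For real $s$ we can thus enclose the first $N$ eigenvalues of $h(s)$ by a circle of bounded radius on which $\|(1+|p|^2)(h(s)-z)^{-1}\|\le C$. Also $h(s+t)=h(s)+2tp_1+t^2$. By the Neumann series there are constants $s_0,c>0$ such that, for $|\Im s|\le2s_0$ and any operator $W$ with $\|W\|\le c$, the corresponding Riesz projection $\Pi(s,W)$ of $h(s)-W$ is defined and has rank $N$. It is analytic in $(s,W)$, and
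\[
\|(1+|p|^2)\Pi(s,W)\|\le C,\qquad\|\Pi(s,W)-\Pi(s,\tilde W)\|\le C\|W-\tilde W\| .
\]

Define recursively
\[
W_0=0,\qquad P_n(s)=\Pi(s,W_n(s)),\qquad W_{n+1}=iF[P_n',P_n].
\]
These families have the same covariance under $s\mapsto s+|b|$ as $h$, and they are self-adjoint for real $s$. Since $[[P_n',P_n],P_n]=P_n'$,
\[
[H,P_n]=-iFP_n'+[W_n,P_n]=[W_n-W_{n+1},P_n].
\]
Let $d_n$ be the supremum of $\|W_{n+1}-W_n\|$ over the strip $|\Im s|\le s_0-nC_2F$. Cauchy's estimates give $d_0\le CF$ and $d_n\le(C/C_2)d_{n-1}$, as long as $\|W_n\|\le c$ on the preceding strip. Fix $C_2$ so that $d_n\le d_{n-1}/2$. Then $\|W_n\|\le2d_0\le c$ for small $F$, and the iteration continues up to $n=\lfloor s_0/(2C_2F)\rfloor$. The last projection $P=P_n$ satisfies the two stated bounds. In addition $\|P-P_0\|\le CF$ and $\|[H,P_0]\|\le CF$.

To compare the spectra, let $I:\Ran P_0\to\Ran P$ be the restriction of $P$. It is invertible, $I^*I=1+O(F^2)$, and
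\[
(PHP)I-I(P_0HP_0)=P[H,P]P_0+P(1-P_0)[H,P_0]P_0=O(F^2).
\]
Hence $[P_0HP_0,I^*I]=O(F^2)$. By the binomial series the same is true with $(I^*I)^{-1/2}$ in place of $I^*I$. So the unitary operator $I(I^*I)^{-1/2}$ conjugates $PHP$ into a self-adjoint perturbation of $P_0HP_0$ of norm $O(F^2)$. This gives the assertion about the eigenvalues, listed in increasing order.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\begin{theorem}\label{TAbs}
There are constants $c_*,F_*>0$ with the following property. If $F<F_*$ and $H$ satisfies an escape estimate of size $M\le e^{c_*/F}$, then there are resonances $z_n$, $n\in\Z$, in $\Im z>-\eta$, none listed more often than its multiplicity, with
\[
z_{n+N}=z_n+Fa,\qquad|z_n-\lambda_n|\le\varepsilon_0^{1/2}.
\]
\end{theorem}

\begin{proof}
Recall that $1/F\le Q\le M\le J\le M^C$. We choose $c_*$ so that $J^{4N^2+6}\le\varepsilon_0^{-1/2}$.

We first group the $\lambda_n$ into clusters. Let $\ell_j=\varepsilon_0J^{4j}$. Then $\ell_{N^2}<1/Q<Fa$. The differences $\lambda_n-\lambda_{n'}$ take fewer than $N^2$ values in $(0,Fa)$. So for some $j<N^2$ none of them lies in $(\ell,J^4\ell]$, where $\ell=\ell_j$. The $\lambda_n$ therefore split into clusters of diameter at most $\ell$, at mutual distance greater than $J^4\ell$. Each cluster has at most $N$ elements.

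Take a cluster with $m$ elements and a point $E$ in it. Let $\cL_0\subset\Ran P$ be the span of its eigenfunctions. On $\cL_0$ we have $\|(H-E)u\|\le2\ell\|u\|$ and $\|p_1u\|\le C\|u\|$.

Let $r=\varepsilon_0^{-1/2}$ and $Z=\zeta(p_1/r)$, where $\zeta\in C_c^\infty(-1,1)$ equals $1$ near $0$. Since $|\zeta'(t)|\le C|t|$,
\[
|\partial_1Z|\le Cr^{-2}|p_1|,\qquad|Z(p+g)-Z(p)|\le Cr^{-2}|g|(|p_1|+|g|).
\]
Thus $\|[H,Z]u\|\le C\varepsilon_0\|u\|$ and $\|(1-Z)u\|\le Cr^{-1}\|u\|$ on $\cL_0$. So $\cL=Z\cL_0$ has dimension $m$ and satisfies the first hypothesis of Lemma \ref{LQuasi} with $\varepsilon=C\ell$. Moreover $\varepsilon J^5(J+r)\le CJ^{-4}$, which is small for small $F$.

The lemma gives $m$ resonances within distance $CJ^3\ell$ of $E$. For small $F$ this distance is less than $J^4\ell/2\le\varepsilon_0^{1/2}$, so different clusters yield different resonances. We make the choice for one cluster in each class modulo $Fa$ and extend it by (\ref{ladder}).
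\end{proof}

Assume now (\ref{NC}). By Theorem \ref{TEsc} there is an escape estimate of size $M=Q^C$. Lemmas \ref{LCont} and \ref{LReal} give part (i) of Theorem \ref{T1}. If $c$ and $F_0$ are small, then $F<F_0$ and $|b|\le e^{c/F}$ imply $M\le e^{c_*/F}$. Part (ii) follows from Theorem \ref{TAbs} and Lemmas \ref{LReal} and \ref{LAd}. \qed

\section{Channeling directions and proof of Theorems \ref{T2} and \ref{T3}}

An electron moving fast in a generic direction orthogonal to $e$ feels only the average
\[
\bar V(x_1)=\sum_{g\in\Z b}V_ge^{ig\cdot x}.
\]
The operator $\bar H=H_0+\bar V$ is the direct sum, over the lines of $\cP$, of the operators $\bar h+|p_\perp|^2$, where
\[
\bar h=-\frac{d^2}{dx^2}+\bar V(x)-Fx\qquad\mbox{on }L^2(\R).
\]
The following lemma says that $\bar h$ cannot trap a state for very long if $\bar V$ is small. It is proved in Appendix \ref{AppA}.

\begin{lemma}\label{L1D}
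For every $\sigma>0$ there are $\mu,F_1>0$ such that, if $\|\bar V\|_{C^2}\le\mu$ and $F<F_1$, then for all $E\in\R$, $K,T\ge1$ and $u$ in the domain of $\bar h$,
\[
\|\one_{|p|\le K}u\|^2\le e^{\sigma/F}K^2T^{-1/3}\big(\|u\|^2+T^2\|(\bar h-E)u\|^2\big).
\]
\end{lemma}

\subsection{Proof of Theorem \ref{T2}}
Let $d=2$ and $\sigma>0$. Choose $b_0$ so that $\|\bar V\|_{C^2}\le\mu$ whenever $|b|\ge b_0$, and let $F<F_1$. The constants $C$ below do not depend on $\sigma$. Take $B$, $K$ and $\delta$ from Theorem \ref{TEsc}, and set
\[
T=\big(C_3K^2Qe^{\sigma/F}\big)^3,\qquad \chi_\infty=\one_{|p_1|\le2K}\one_{|p_\perp|\ge T^4},
\]
with $C_3$ a large constant. Since $\cT\subset\{|p_1|\le2K\}$,
\begin{equation}\label{split}
\one_\cT\le\chi_\infty+\one_{|p|\le2T^4}.
\end{equation}

We first transfer Lemma \ref{L1D} to $H$. Let $Z=\zeta(p_1/T)\one_{|p_\perp|\ge T^4}$, where $\zeta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. If $g\in\Gamma^*\setminus\Z b$ then $|g_\perp|\ge c_0/|b|$. If also $|g|\le T$ and $Z(p+g)\neq0$, then, because $e^\perp$ is one-dimensional,
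\[
|\omega_g(p)|=\big|2g\cdot(p+g)-|g|^2\big|\ge2c_0T^4/|b|-5T^2\ge T^2 .
\]
Hence
\[
X_1=\sum_{g\notin\Z b,\ |g|\le T}V_gT_g\frac{Z(p+g)}{\omega_g(p)}
\]
has norm $O(T^{-2})$. By (\ref{comm}), $[H_0,X_1]=Z(V-\bar V)+O(1/T)$. Also $[\bar H,Z]=O(1/T)$, because $\bar V$ commutes with $p_\perp$. Therefore
\[
\bar H(Z+X_1)-(Z+X_1)H=O(1/T).
\]
We apply Lemma \ref{L1D} to $(Z+X_1)u$ on each line of $\cP$ and add up. As $\chi_\infty Z=\chi_\infty$, we get for all $u\in\cD$ and $E\in\R$
\begin{equation}\label{obs}
\|\chi_\infty u\|^2\le\frac{C}{C_3}\big(\|u\|^2+T^2\|(H-E)u\|^2\big).
\end{equation}

Fix a real $\phi\in C_c^\infty(0,1)$ with $\int\phi^2=1$, and write $\chi_\infty(t)=e^{itH}\chi_\infty e^{-itH}$. Apply (\ref{obs}) to $u=\int\phi(t/T)e^{it(E-H)}\psi\,dt$ and integrate over $E$. By Plancherel's theorem, for $C_3$ large,
\[
\frac1T\int_0^T\phi(t/T)^2\chi_\infty(t)\,dt\le\frac14 .
\]
The self-adjoint operator
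\[
B_1=-\int_0^T\Big(\int_{t/T}^1\phi^2\Big)\chi_\infty(t)\,dt
\]
has norm at most $T$. Integration by parts shows that it preserves $\cD$ and that
\[
i[H,B_1]=\chi_\infty-\frac1T\int_0^T\phi(t/T)^2\chi_\infty(t)\,dt\ge\chi_\infty-\frac14 .
\]
Together with (\ref{preesc}) and (\ref{split}) this gives
\[
\cC_{B+F\delta^2B_1}\ge F\delta^2\big(\tfrac14-\one_{|p|\le2T^4}\big).
\]
So $H$ satisfies an escape estimate of size $M=(Qe^{\sigma/F})^C$. Choose $\sigma=c_*/(2C)$, and then $c$ and $F_0$ small. Then $M\le e^{c_*/F}$, and we conclude as for Theorem \ref{T1}. \qed

\subsection{Proof of Theorem \ref{T3}}
Now $\bar V$ is not constant, so it has an open gap by Borg's theorem. Theorem \ref{T1} with $d=1$ applies to $\bar h$ for small $F$. The resonances of $\bar h$ are discrete, periodic and not real, so there is one, $z_*$, closest to the real axis. Set $\gamma(F)=-\Im z_*$, which lies in $(0,e^{-c_b/F}]$. The cut-off resolvent $\bar\cR_r$ of $\bar h$ is analytic for $\Im z>-\gamma(F)$, and it has a pole at $z_*$ if $r$ is large.

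Choose $w\in e^\perp$ with $w\cdot g\ne0$ for all $g\in\Gamma^*\setminus\Z b$. Take points $q_n\in\cP\cap e^\perp$ at bounded distance from the ray $\R_+w$, with $|q_{n+1}|^2\ge|q_n|^2+1$. Then $|q_n\cdot g|\to\infty$ for all these $g$. By Weyl's equidistribution theorem for sequences with gaps bounded below, the numbers $|q_n|^2$ are dense modulo $Fa$ for almost every $F$. Fix such an $F$.

Let $\lambda\in\R$. Along a subsequence there are $\gamma_n\in\Gamma$ with $t_n:=|q_n|^2+Fe\cdot\gamma_n\to\lambda$. Let $I_n:L^2(\R)\to L^2(\cP)$ be the isometry which places a function of $p_1$ on the line $q_n+\R e$ and multiplies it by $e^{i\gamma_n\cdot p}$. Then $\bar HI_n=I_n(\bar h+t_n)$. For $\psi\in C_c^\infty(\R)$ put
\[
u_n=I_n\psi-\sum_{g\notin\Z b,\ |g|\le L_n}V_gT_g\,\omega_g^{-1}I_n\psi .
\]
Here $L_n\to\infty$ so slowly that the $|\omega_g|$ in the sum tend to infinity uniformly on the support of $I_n\psi$. Then $u_n-I_n\psi\to0$, and (\ref{comm}) gives $Hu_n-I_n(\bar h+\lambda)\psi\to0$. Since $C_c^\infty$ is a core for $\bar h$,
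\begin{equation}\label{limit}
I_n^*\cR_r(z)I_n\to\bar\cR_r(z-\lambda)\qquad\mbox{strongly, for }\Im z>0 .
\end{equation}

Suppose that $\cR_r$ has a continuation as in the statement. Remove its poles from the domain. What is left is connected and still meets the line. Follow a path in it from the upper half-plane to its first point $z_0$ on the line, and take $\lambda=z_0-z_*$. The left side of (\ref{limit}) is uniformly bounded near the path. By Vitali's theorem $\bar\cR_r(z-\lambda)$ stays bounded as $z\to z_0$ along the path. This contradicts the pole at $z_*$.

For the sum of cosines, $H$ is a direct sum of real translates of $\bar h$. So $\cR_r$ is a direct sum of real translates of $\bar\cR_r$. The norm of $\bar\cR_r(z)$ is periodic in $\Re z$, and hence $\cR_r$ is analytic for $\Im z>-\gamma(F)$. Finally, (\ref{gap}) holds with $N=1$ because the first gap of the Mathieu operator is open. \qed

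\begin{remark}
In this example each transverse mode has its own one-dimensional ladder. The union of these ladders is dense in a line, and no isolated resonance survives.
\end{remark}

\appendix

\section{Proof of Lemma \ref{L1D}}\label{AppA}

Here $C$ is an absolute constant and $C_\mu$ depends only on $\mu$. Let $F\le\mu\le1/4$, and put $y=Fx+E$, $q=y-\bar V$ and $y_0=\sqrt\mu$. After normalization we have
\[
-u''-qu=f,\qquad\|u\|\le1,\qquad\|f\|\le1/T .
\]

\emph{The region $y_0\le y\le2T^2$.} Here $y/2\le q\le2y$. The Liouville substitution $d\xi=\sqrt q\,dx$, $w=q^{1/4}u$ gives
\[
w_{\xi\xi}+w=\vartheta w-q^{-3/4}f,\qquad\vartheta=\frac{q''}{4q^2}-\frac{5q'^2}{16q^3}.
\]
Since $|q'|\le2\mu$ and $|q''|\le\mu$, in this region
\[
|\vartheta|\le C,\qquad\int|\vartheta|\,d\xi\le\frac{C\mu^{3/4}}{F},\qquad\int q^{-3/4}|f|\,d\xi\le\frac{C}{\sqrt{FT}} .
\]
The part $T^2\le y\le2T^2$ has $\xi$-length at least $T^3/(2F)$, and there $\int|w|^2d\xi=\int q|u|^2dx\le CT^2$. So $\int|w|^2d\xi\le CF/T$ on some interval of unit $\xi$-length. By the equation, $|w|+|w_\xi|\le C(FT)^{-1/2}$ on that interval. Gronwall's inequality for $(|w|^2+|w_\xi|^2)^{1/2}$ now gives
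\begin{equation}\label{pt}
|u|\le C_\mu(FT)^{-1/2}e^{C\mu^{3/4}/F}
\end{equation}
in the whole region, and the same bound for $|u'|$ at $y=y_0$.

\emph{The region $|y|\le y_0$.} Its length is $2y_0/F$, and $|q|\le2y_0$ in it. Gronwall's inequality for $\sqrt{y_0}\,|u|+|u'|$ costs a factor $\exp(Cy_0^{3/2}/F)=\exp(C\mu^{3/4}/F)$. Also $\int|f|\,dx\le F^{-1/2}/T$. So (\ref{pt}) holds here for $u$ and $u'$, with larger constants.

\emph{The region $y\le-y_0$.} Here $-q\ge y_0/2$. Multiply the equation by $\bar u$, integrate and take real parts. The boundary term $\frac12(|u|^2)'$ tends to zero along some sequence going to $-\infty$, so
\[
\frac{y_0}2\int_{y\le-y_0}|u|^2dx\le|uu'|\big|_{y=-y_0}+\frac1T .
\]

Let $X=T^{1/3}$. The three estimates together give
\[
\|\one_{|y|\le X}u\|^2\le C_\mu F^{-2}e^{C\mu^{3/4}/F}\,T^{-2/3}.
\]
Finally let $Z=\zeta(p/K)$, where $\zeta\in C_c^\infty(-2,2)$, $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. The identity $yZu=Z(p^2+\bar V)u-Zf+[y,Z]u$ gives $\|yZu\|\le CK^2$. Hence
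\[
\|\one_{|p|\le K}u\|^2\le\langle Zu,u\rangle\le\|\one_{|y|\le X}u\|+CK^2/X .
\]
The lemma follows on choosing first $\mu$ with $C\mu^{3/4}\le\sigma$, and then $F_1$ small. \qed

\end{document}
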